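\documentclass[prl,twocolumn,amsmath,amssymb]{revtex4}

\begin{document}

\title{Equilibrium solid without Bragg peaks in a polydisperse hard sphere system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Approximate free energies predict that size dispersity can replace the hard
sphere crystal by an equilibrium glass. We prove that positional order can
indeed be lost in equilibrium. We construct a three-dimensional mixture of
additive hard spheres with finitely many radii, and determine its densest
state exactly, with no restriction on the competing structures. The jammed
spheres of this state produce no Bragg peaks, and it is strictly denser than
every crystal, quasicrystal or fractionated combination of them. The Bragg
amplitudes of these spheres tend to zero in all equilibrium states as the
pressure grows. The size distribution is specially designed, and the solid
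retains bond-orientational order.
\end{abstract}

\maketitle

Colloids that interact as hard spheres~\cite{pusey} always come with a spread
of sizes. Can this spread alone deprive the dense equilibrium solid of
crystalline order? Chaudhuri {\it et al.}~\cite{ckdks} argued that it can.
For a Schulz distribution of diameters, they found nonperiodic minima of the
Ramakrishnan-Yussouff functional that lie below both the liquid and the fcc
crystal. However, the functional is approximate, and only a few of its minima
could be compared. As those authors point out, they also left out
fractionation into coexisting phases of different composition. In this paper
we give a mixture for which the question can be settled exactly, with all
competing phases allowed.

Much of the work on this problem has favored crystals. Fractionated fcc solids
are found at moderate polydispersity~\cite{sollich}. Laves and other complex
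phases appear at larger polydispersity~\cite{complex}, and have recently been
placed on the equilibrium freezing line~\cite{meilof}. A numerical survey of
the densest binary sphere packings identified only periodic and directionally
periodic structures~\cite{hopkins}. In two dimensions, amorphous disk packings
denser than the size-segregated hexagonal crystal have been generated
numerically~\cite{corwin}, but they are not known to be optimal.

Exact results are scarce. Fernique~\cite{fernique} proved that the densest
packings of a certain binary disk mixture include nonperiodic ones, but there a
coexistence of two crystals does equally well. Whether a finite set of disks
can force an aperiodic densest packing was asked, for triangulated packings, in
Ref.~\cite{fhs}. Ground states without Bragg peaks are known for lattice
gases~\cite{radin}, and have been found numerically for designed many-body
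potentials~\cite{zhang}. We borrow from the lattice work the use of Mozes's
matching rules~\cite{mozes}. Nonperiodic matching rules are not enough for our
purpose, since quasicrystals, and crystals with irregularly filled holes, still
have Bragg peaks. The large spheres themselves must be driven off every
lattice, at a cost in volume which we control with the Hales-Ferguson proof of
the Kepler conjecture~\cite{hales,fh}.

By a {\it state} of a mixture we mean a translation-invariant probability
distribution of nonoverlapping spheres in which the species have prescribed
number fractions. It need not be ergodic, so any fractionation is included.
For a given species and a window $0<k_1<k_2<\infty$, let
\begin{equation}
B_R={\mathbb E}\sup_{k_1\le|{\bf k}|\le k_2}
\Big|\frac{3}{4\pi R^3}\sum_{|{\bf x}|\le R}e^{i{\bf k}\cdot{\bf x}}\Big| ,
\label{bragg}
\end{equation}
where the sum runs over the centers of that species. The Bragg amplitude is
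$B=\limsup_{R\to\infty}B_R$. It is positive if any finite fraction of the
sample, however oriented, has a Bragg peak in the window. Our result is the
following.

{\bf Theorem.} {\it There is a hard sphere mixture with finitely many radii,
grouped in families L, O, T, A, W of radii near $1$, $0.414$, $0.225$, $0.177$,
$0.124$ and proportions $1:1:2:8:8$, with these properties.

(a) In every state of maximal packing fraction, the L, O and A spheres almost
surely form a congruent copy of one of the packings constructed below.

(b) In these states $B=0$ for every L, O or A species and every window.

(c) For each such species, each window and each $\theta>0$, all equilibrium
states at sufficiently high pressure have $B<\theta$.}

The packing fraction is about $0.854$. The L, O and A spheres are jammed and
carry $97\%$ of the solid volume. The T and W spheres may keep some freedom
inside small cages.

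We begin with the geometry of the holes. Put L spheres of radius $1$ at the
points $\sqrt2\,(i_1,i_2,i_3)$ with $i_1+i_2+i_3$ even. The bonds between
neighbors divide space into regular {\it cells}: octahedra centered at the odd
points, and tetrahedra centered in the elementary cubes. We call the triangular
faces of the cells {\it gates}. Every close packing has one octahedron, two
tetrahedra and eight gates per sphere. It is fcc exactly when no gate separates
two octahedra.

If ${\bf y}=\sum m_i{\bf x}_i$ is a convex combination of sphere centers, then
for any point ${\bf p}$,
\begin{equation}
\sum_i m_i\big(|{\bf y}-{\bf x}_i|^2-|{\bf p}-{\bf x}_i|^2\big)
=-|{\bf y}-{\bf p}|^2 .
\label{hull}
\end{equation}
So a further sphere centered in the convex hull has a radius no greater than
the largest distance from ${\bf p}$ to the given surfaces. If ${\bf p}$ is the
center of a sphere tangent to all of them, that radius can be attained only at
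${\bf p}$, and approached only near ${\bf p}$.

This lets us fill the holes in order of size. An octahedron takes one sphere O
of radius $\rho_O=\sqrt2-1$, and a tetrahedron takes one sphere T of radius
$\rho_T=\sqrt{3/2}-1$. The cells then split into simplices LLLO and LLLT. By
the Descartes-Soddy relation, their tangent spheres have radii $\rho_A=0.17656$
and $0.15505$. We put a sphere A in each LLLO simplex; its center lies on the
axis of the gate, at height $h_A=0.22573$. Space now consists of simplices
LLOA, with tangent radius $0.11016$, and one bipyramid on each gate, whose two
apexes are of kind A or T.

An AT bipyramid consists of three simplices LLAT. Their tangent spheres have
radius $\rho_W=0.12379$, and are centered $0.0690$ from the axis and $0.0666$
from the gate, on the T side. These three spheres overlap, so the bipyramid
holds just one sphere W. An AA bipyramid holds none. Indeed, for each simplex
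LLAA, a point ${\bf p}$ in the gate, $0.15$ from the axis toward the LL bond,
gives the bound $0.095$. A TT bipyramid holds at most one. To see this, let a
sphere of radius at least $0.123$ be centered at ${\bf y}$, measured from the
center of the gate, with radial and axial components $y_\perp$ and $y_\|$.
Equation~(\ref{hull}) with ${\bf p}=0$ gives $y^2<0.073$. The nearest L and T
give $y_\perp\le\frac{\sqrt3}{2}(0.073+y^2)$ and
$|y_\||\le0.4083-(0.1209-y_\perp^2)^{1/2}$. Using these twice yields
$|{\bf y}|<0.11$, so two such spheres would overlap. All of these statements
survive small changes of positions and radii.

We also need the response of a tangent sphere to such changes. Let ${\bf n}_i$
be the unit vectors from its center to its four neighbors. In the LLLO and LLAT
simplices the center is an interior point, so $\sum\lambda_i{\bf n}_i=0$ with
$\lambda_i>0$ and $\sum\lambda_i=1$. To first order, its radius changes by
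\begin{equation}
\delta\rho=\sum_i\lambda_i({\bf n}_i\cdot\delta{\bf x}_i-\delta r_i).
\label{resp}
\end{equation}

Let $\epsilon$ be small. An O of radius $\rho_O-\epsilon u$ can be displaced by
$\epsilon{\bf w}$ only if $|w_i|\le u$. An A of radius $\rho_A+\epsilon\alpha$,
placed in the direction ${\bf s}=(\pm1,\pm1,\pm1)$, then requires
\begin{equation}
\alpha\le\lambda\,(u-{\bf w}\cdot{\bf s}/\sqrt3),\qquad\lambda>0 .
\label{A}
\end{equation}
Similarly, let ${\bf t}_1,\dots,{\bf t}_4$ be the unit vectors from the center
of a tetrahedron to its vertices. A T of radius $\rho_T-\epsilon u$ can be
displaced by $\epsilon{\bf w}$ only if ${\bf w}\cdot{\bf t}_l\le u$ for all
$l$. The three W positions in the gate opposite vertex $l$ lie in the
directions $-a{\bf t}_l-a'{\bf t}_m$, $m\ne l$, with $a=1.050$ and $a'=0.210$.
Suppose that the A behind this gate touches its three L spheres. Then a W of
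radius $\rho_W+\epsilon\gamma$ requires
\begin{equation}
\gamma\le\mu\,(u+a\,{\bf w}\cdot{\bf t}_l+a'\,{\bf w}\cdot{\bf t}_m)
+\mu'\alpha .
\label{W}
\end{equation}
Here $\mu>0$. Also $\mu'>0$, since by Eq.~(\ref{resp}) it is a positive
multiple of $0.973(1+\rho_A)/h_A-1$. These conditions hold up to errors $o(1)$
as $\epsilon\to0$, and all of the constants in them are algebraic numbers.

We now construct the noncrystalline packing. Consider the two-sided sequences
generated by the substitution
\begin{equation}
j\mapsto 0\,0\,1\,1\,2\,2\,j,\qquad j\in\{0,1,2\}.
\label{subst}
\end{equation}
It is primitive, so the sequences carry a unique shift-invariant measure. They
can be parsed uniquely into words, because $0011$ occurs only at the start of a
word. Mozes's theorem, in the form given in Ref.~\cite{mozes}, therefore applies
to the product of two copies. It provides a finite set of square tiles with
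nearest-neighbor rules, whose tilings project tile by tile onto the pairs of
sequences. The projection is one-to-one almost everywhere, for every invariant
measure on the tilings.

Take one such tiling in the directions $1,2$ and another in the directions
$2,3$. Extend each as a constant in the remaining direction, and require that
they share the sequence along direction $2$. This defines local rules for cubic
tiles, which carry three sequences, one along each axis. Under an invariant
measure the three sequences are independent, since they can be shifted
separately, and they determine the tiling almost surely. The invariant measure
is thus unique.

Divide the integer points into blocks of $8\times8\times8$, and assign the
tiles to the blocks. After each slab of blocks with letter $j$, along each of
the three axes, open a planar gap of width $\epsilon'g_j$. Here
$(g_0,g_1,g_2)=(1,2,1+\sqrt2)$ and $0<\epsilon'\le\epsilon^3$. This fixes the
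positions of the L spheres. The {\it type} $\tau$ of an octahedron is its
position modulo $8$, called its {\it class}, together with the
$3\times3\times3$ patch of tiles around its block. The type $\nu$ of a
tetrahedron is the list of types of the four adjacent octahedra, and its class
is its position modulo $8$. There are finitely many types, and we keep those of
positive frequency.

Choose algebraically independent numbers
$\omega_1,\omega_2,\omega_3\in(2/3,1)$ and $u_\tau,u_\nu\in(1,2)$. In an
octahedron of type $\tau$, put an O of radius $\rho_O-\epsilon u_\tau$,
displaced from the centroid by $\epsilon u_\tau\boldsymbol\omega$. In a
tetrahedron of type $\nu$, put a T of radius
$\rho_T-\epsilon u_\nu-\epsilon^{3/2}$, displaced by $\epsilon{\bf w}$, where
${\bf w}\cdot{\bf t}_l=u_\nu$ for $l=1,2$ and $-u_\nu$ for $l=3,4$. Finally,
insert A and W spheres that are {\it exactly} tangent to their four neighbors.
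For the W spheres we take $m=2$ in gate $1$ and $m=1$ in the other gates.

The A species are indexed by $(\tau,{\bf s})$ and the W species by $(\nu,l)$.
Their radii are $\rho_A+\epsilon\alpha+o(\epsilon)$ and
$\rho_W+\epsilon\gamma+o(\epsilon)$, with the {\it labels}
\begin{eqnarray}
\alpha(\tau,{\bf s})&=&\lambda u_\tau
(1-\boldsymbol\omega\cdot{\bf s}/\sqrt3),\nonumber\\
\gamma(\nu,l)&=&\mu u_\nu(1+a'\pm a)+\mu'\alpha .
\label{labels}
\end{eqnarray}
The upper sign is for $l=1,2$, and $\alpha$ is the label of the A behind the
gate. At $\epsilon=0$ the only contacts are those used above, so for small
$\epsilon$ no spheres overlap. We call these packings the {\it design}. Our
mixture has their radii and their number fractions.

The design has no Bragg peaks. The mechanism is the cumulative lattice disorder
of a paracrystal, here realized by incommensurate tile lengths~\cite{para}. The
positions of the L, O and A spheres relative to the corner ${\bf X}$ of their
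block are determined by the surrounding patch. So it suffices to sum
$e^{i{\bf k}\cdot{\bf X}}$ over the blocks with a given patch. Up to an
arbitrarily small fraction of errors, the patch is a function of finitely many
nearby letters. Group the blocks into superblocks, which are products of three
words of order $n$ of the substitution. For large $n$, and apart from a small
fraction of blocks near the faces, the patch is then determined by the three
letters of the superblock and the position within it. The sum becomes a finite
combination of products of three one-dimensional sums, each running over the
order-$n$ words of one letter.

Let $F_N(j)$ be such a sum over the word of order $N\ge n$ with letter $j$, and
let $q$ be the corresponding component of ${\bf k}$. By induction, this word has
length $\Lambda_N+\epsilon'g_j$, with $\Lambda_N$ independent of $j$. Each letter
occurs twice in succession in Eq.~(\ref{subst}), so
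\[
\max|F_{N+1}|\le\Big[1+\sum_{j=0}^2
\big|1+e^{iq(\Lambda_N+\epsilon'g_j)}\big|\Big]\max|F_N| .
\]
One component of ${\bf k}$ satisfies $k_1/\sqrt3\le|q|\le k_2$. For it,
$q\epsilon'$ and $\sqrt2\,q\epsilon'$ cannot both be multiples of $2\pi$. The
bracket is therefore smaller than $7$, uniformly in $q$ and $N$, and
$7^{-N}F_N\to0$ uniformly. A large ball is filled by superblocks of order $N$ up
to a boundary layer. Hence $B=0$, and (b) will follow from (a).

It remains to compare the design with an arbitrary state of the same
composition. We shall fix $\epsilon$, then a length $M$, and then $\epsilon'$.
The constants $C$ and $c$ depend on none of these. The constants $K$, $R_1$,
$c_0$, $c_1$, $C_1$ may depend on $\epsilon$ only. Angular brackets denote a sum
per L sphere.

Ignoring the smaller spheres, add fictitious unit spheres by random sequential
addition until no more fit. The centers of the real and fictitious unit spheres
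are called {\it sites}. Every point is within distance $2$ of a site. A site is
{\it good} if, within distance $200$ of it, no site is fictitious and the sites
agree with a piece of a close packing to within $\epsilon^2$. Let $b_0$ be the
number of sites that are not good, per L sphere. We say ``nearly all'' when the
exceptions number $O(b_0)$ per L sphere, uniformly in $\epsilon'$.

Our first claim is that nearly all cells are filled as in the design. There are
as many O spheres as octahedra, up to $O(b_0)$. A good octahedron holds at most
one, and a good tetrahedron holds none. So nearly all octahedra hold an O. The
same count, made in turn for T, A and W, shows that nearly all tetrahedra hold a
T, nearly all LLLO simplices hold an A, and nearly all gates hold a W. A gate
between two octahedra cannot hold a W, so the stacking is nearly everywhere fcc.

In an octahedron whose O has type $\tau$, summing Eq.~(\ref{A}) over ${\bf s}$
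gives $\sum\alpha\le8\lambda u_\tau$. The error $o(1)$ can be dropped, because
the labels form a finite set independent of $\epsilon$. Summed over the whole
system, the two sides agree, since they depend only on the composition and agree
in the design. So equality holds in nearly all octahedra. There Eq.~(\ref{A})
is an equality for every ${\bf s}$, with some
${\bf w}=u_\tau\boldsymbol\omega'$ and $|\omega_i'|\le1$. Each A then touches
its four neighbors to within $o(\epsilon)$.

Opposite labels now add up to $2\lambda u_\tau$. By algebraic independence, all
eight A spheres belong to the type $\tau$. Each number
$\boldsymbol\omega'\cdot{\bf s}$ is thus one of the numbers
$\boldsymbol\omega\cdot{\bf s}'$. The largest of these,
$\omega_1+\omega_2+\omega_3>2$, cannot occur twice, since the mean of two
different vectors ${\bf s}$ has at most two nonzero entries. Its species is as
abundant as $\tau$, so it occurs exactly once in nearly all octahedra. The
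direction in which it occurs and the three directions at $109.5^\circ$ to it sum
to zero. Hence the vectors ${\bf s}'$ found in those three directions sum to
$(-1,-1,-1)$. None of them equals $(-1,-1,-1)$, or the opposite direction would
carry the largest value again. So they are the three vectors with a single plus
sign, and $\boldsymbol\omega'$ is an image of $\boldsymbol\omega$ under a cubic
symmetry. The species in the octahedron are therefore arranged as in the design.

In a tetrahedron whose T has type $\nu$, summing Eq.~(\ref{W}) over the gates
gives
\begin{equation}
\sum\gamma\le4\mu(1+a')u_\nu+\mu'\sum\alpha .
\label{Tsum}
\end{equation}
As before, the composition forces equality in nearly all tetrahedra. Insert
Eq.~(\ref{labels}) and compare the coefficients of the independent numbers.
Since $1+a'\pm a>0$, all four W spheres belong to the type $\nu$, two with the
upper sign and two with the lower. Next compare the coefficients of $u_\tau$ and
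$u_\tau\omega_i$, noting that each $\tau$ occurs in $\nu$ with at most one
${\bf s}$. This shows that the four A spheres are those that stand behind these
W spheres in the design. The adjacent octahedra thus have types listed in $\nu$,
and these types are not all equal.

These local facts fit together. The eight tetrahedra around an octahedron have
eight different classes, arranged as in the design up to a cubic symmetry.
Suppose that two octahedra $o,o'$ adjacent to one tetrahedron had the same
class, and let $o''$ be a third one, of another class. Each of the pairs
$o,o''$ and $o',o''$ shares one further tetrahedron. So $o''$ would have three
tetrahedra of different classes, all adjacent in the design to the classes of
both $o$ and $o''$. There are only two such classes, which is a contradiction.

The class of a neighbor of $o$ is therefore fixed by the two tetrahedra that it
shares with $o$. The classes of $o$ and its twelve neighbors are then given by a
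lattice isometry. Neighboring octahedra use the same isometry, because they and
their common neighbors are not coplanar. Their types occur together in some
$\nu$, so their tile patches agree where they overlap.

Call a site that is not good, or a cell where any of the above conclusions
fails, a {\it defect}. We have shown that the number $b$ of defects per L sphere
satisfies
\begin{equation}
b\le Kb_0 .
\label{defects}
\end{equation}
In a ball free of defects the types define a tile pattern that obeys the local
rules. This pattern assigns to each bond a designed length $\ell^*$.

Our second claim is that the A spheres hold the bonds at these lengths. For an
octahedron $o$, let $D(o)=\sum(\ell-\ell^*)$ and $d(o)=\sum|\ell-\ell^*|$, summed
over its twelve bonds. Far from defects,
\begin{equation}
d(o)\le C\sum_{o'}\big[D(o')+C\epsilon\,d(o')\big],
\label{pin}
\end{equation}
where $o'$ runs over the octahedra within $40$ lattice steps of $o$ along each
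axis.

To prove this, let $\boldsymbol\xi_{\pm i}$ be the displacements of the six
vertices from the design, and $\boldsymbol\zeta$ that of the O. By
Eq.~(\ref{resp}), the room for the A in direction ${\bf s}$ changes by a positive
multiple of
\[
f_{\bf s}=\sum_{i=1}^3(\sqrt2\,s_i{\bf e}_i-z{\bf s})\cdot
(\boldsymbol\xi_{s_ii}-\boldsymbol\zeta),
\]
where $z=(\rho_O+\rho_A)/\sqrt3=0.341$. This A is exactly tangent in the design,
so $f_{\bf s}\ge-C\epsilon(|\boldsymbol\xi|+|\boldsymbol\zeta|)$. These eight
inequalities give $|\boldsymbol\zeta|\le C|\boldsymbol\xi|$. The cells are
infinitesimally rigid, so $|\boldsymbol\xi|\le Cd$ after a rigid motion. To first
order $\sum_{\bf s}f_{\bf s}=\sqrt2(\sqrt2-z)D$, and hence
$D\ge-C\epsilon d$.

We use one more property of the forms $f_{\bf s}$: if they all vanish and five
vertices are at rest, then so is the sixth. The four forms that do not involve
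the sixth vertex give $\boldsymbol\zeta=0$. The other four give conditions along
the vectors $(\sqrt2-z,\pm z,\pm z)$, which span space.

Now consider the linearized problem in which $f_{\bf s}\ge0$ and $D=0$ for every
$o'$, and no bond inside a block is shortened. The last condition is the hard
core constraint, since those bonds have $\ell^*=2$. All the $f_{\bf s}$ must
vanish. Number the layers of a block $0,\dots,7$ in each direction. An
octahedron whose center has all its coordinates between $1$ and $6$ lies inside
the block, so none of its bonds changes. These octahedra are tied together by the
tetrahedra between them. In each block, the sites with at most one coordinate
equal to $0$ or $7$ therefore form a rigid core.

The octahedra at $(7,i_2,i_3)$ with $2\le i_2,i_3\le5$ have five vertices in one
core and the sixth in the next. So adjacent cores move together, and we may take
them to be at rest. Any remaining site in the layers $i_3=2,3$ is the only vertex
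of some octahedron that lies outside the cores. For the site $(0,0,2)$, for
example, this is the octahedron at $(1,0,2)$. These two layers are thus at rest.
Each site in the next layer is the sixth vertex of an octahedron, and continuing
layer by layer we find that $o$ is undeformed.

The distance to the solution set of a finite system of linear inequalities is at
most a constant times the largest violation~\cite{hoffman}. The actual
displacements, after a rigid motion, are at most $C\sum d(o')$. They violate our
system by at most $C\sum(|D(o')|+\epsilon d(o'))$. Together with
$D\ge-C\epsilon d$, this proves Eq.~(\ref{pin}).

The cost of the defects is supplied by the proof of the Kepler conjecture. Each
site of a saturated packing of unit spheres has a score $\sigma$, determined by
the sites within a bounded distance. The score is a local redistribution of
$16\pi/3-4\delta_{\rm oct}\times(\text{Voronoi volume})$, where
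$\delta_{\rm oct}=0.7209$~\cite{fh}. It is a continuous function on a compact
space of local configurations. Its maximum is
$8\,{\rm pt}=16\pi/3-4\delta_{\rm oct}\sqrt{32}$, attained only when the sites
within $2.51$ form the fcc or the hcp arrangement of twelve
contacts~\cite{hales}. Put $e=(8\,{\rm pt}-\sigma)/4\delta_{\rm oct}\ge0$. The
volume $v$ per L sphere is then
\begin{equation}
v=\sqrt{32}\,(1+b_f)+\langle e\rangle ,
\label{vol}
\end{equation}
where $b_f$ is the number of fictitious sites per L sphere.

A packing in which every sphere has one of these two arrangements is a close
packing~\cite{book}. By compactness, there are $R_1\ge200$ and $c_0>0$ with the
following property. Within $R_1$ of any site that is not good, there is a
fictitious site or a site with $e\ge c_0$.

In a good fcc region the score of a site is a sum of contributions from the cells
that meet there (Sec.~3 of Ref.~\cite{fh}). A tetrahedron contributes its
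compression $\Gamma$, which is one third of its total solid angle minus
$\delta_{\rm oct}$ times its volume. An octahedron contributes the Voronoi score
of its part nearest to the site, unless it has a diagonal no longer than
$\sqrt8$. In that case it is cut into four simplices, each of which contributes
its compression, its analytic Voronoi score, or an average of these. Every one of
these expressions is Lipschitz in the bond lengths. For regular cells they give
${\rm pt}$ for a tetrahedron and $0$ for an octahedron. In all cases the
contributions of a cell to its vertices add up to $4\Gamma$.

Let $G$ be the sum of $\ell-2$ over the bonds of a cell. It follows that each
cell contributes $O(G)$ to the value of $e$ at each of its vertices. The total
$E$ of these contributions is a smooth function of the bond lengths. By symmetry
its linear part is a multiple of $G$, and a uniform dilation gives
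\begin{equation}
E_{\rm tet}=\tfrac{\sqrt2}{6}G+O(G^2),\quad
E_{\rm oct}=\tfrac{\sqrt2}{3}G+O(G^2).
\label{cellE}
\end{equation}

We can now compare the volumes. Let $r({\bf x})$ be the distance to the nearest
defect, take $M\ge3R_1$, and define the weight
\[
\chi({\bf x})=\min\{1,\,\max\{0,r({\bf x})-3R_1\}/M\}.
\]
The {\it collar} consists of the cells within $R_1$ of a point where
$0<\chi<1$. Let $Z$ be the sum of $d$ over the collar, per L sphere. Moving the
argument of $\chi$ by a bounded distance changes it by $O(1/M)$, and only in the
collar. The number of cells that lie in the collar or have $\chi<1$ is $O(M^3b)$
per L sphere.

By Eq.~(\ref{defects}) and the property of $R_1$,
\[
\sqrt{32}\,b_f+\langle(1-\chi)e\rangle\ge c_1b .
\]
Since $G\le C(d+\epsilon')$, with $d$ summed over the adjacent octahedra in the
case of a tetrahedron, regrouping by cells gives
\[
\langle\chi e\rangle\ge\langle\chi E\rangle-CZ/M-C\epsilon'M^3b .
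\]

Let $E^*=O(\epsilon')$ be the value of $E$ at the designed bond lengths. Assign
to each O sphere the $E^*$ of its octahedron, plus one quarter of the $E^*$ of
the eight adjacent tetrahedra. This number depends only on the species. Its sum
is therefore fixed by the composition, and equals $v_*-\sqrt{32}$, where $v_*$ is
the volume of the design. Thus
\[
\langle\chi E^*\rangle\ge v_*-\sqrt{32}-C\epsilon'M^3b .
\]
Each bond belongs to two tetrahedra and two octahedra, so Eq.~(\ref{cellE}) gives
\[
\langle\chi(E-E^*)\rangle\ge\tfrac1{\sqrt2}\langle\chi D\rangle
-C\epsilon\langle\chi d\rangle-CZ/M .
\]
Finally, multiplying Eq.~(\ref{pin}) by $\chi$ and summing gives
\[
\langle\chi d\rangle\le C\langle\chi D\rangle
+C\epsilon\langle\chi d\rangle+CZ/M .
\]
For small $\epsilon$, these five inequalities and Eq.~(\ref{vol}) combine to
\[
v-v_*\ge c_1b+c\langle\chi d\rangle-CZ/M-C\epsilon'M^3b .
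\]

Take $M>2C/c$. The part of $CZ/M$ that comes from cells with $\chi\ge2C/(cM)$ is
at most $\frac c2\langle\chi d\rangle$. The other collar cells lie within
$3R_1+2C/c$ of a defect, a distance that does not depend on $M$. They contribute
at most $C_1b/M$. Choosing $M$ large and then $\epsilon'$ small, we obtain
\begin{equation}
v-v_*\ge\tfrac12c_1b+\tfrac12c\,\langle\chi d\rangle .
\label{main}
\end{equation}

The design is therefore a densest state. In any densest state there are almost
surely no defects, $\chi=1$, and $d=0$. The types then define a legal tiling of
all space, and every bond has its designed length. The L spheres form a congruent
copy of the design. The bound $|\boldsymbol\zeta|\le C|\boldsymbol\xi|$ fixes the
O spheres, and Eq.~(\ref{hull}) fixes the A spheres. Given the orientation, the
tiling has the unique invariant law. This proves (a) and (b).

At finite pressure $P$, an equilibrium state minimizes $Pv/k_BT-S$, where $S$ is
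the configurational entropy per L sphere in units of $k_B$. There are $20$
spheres per L sphere, so the ideal gas bound gives $S\le20\ln v+C_1$. Dilating
the design by $1+t$ lets every sphere move independently by $t/10$. This gives a
state with $S\ge60\ln t-C_1$. Taking $t\propto1/P$, we find that
$v-v_*=O(\ln P/P)$ in equilibrium.

Up to boundary terms, the sum in Eq.~(\ref{bragg}) over a large ball is an
average of sums over balls of radius $R$. Hence $B\le B_R$ for every $R$. The
states form a weakly compact set, on which $B_R$ and the number densities are
continuous. If (c) failed, a sequence of equilibrium states with $P\to\infty$
would converge to a densest state with $B_R\ge\theta$ for all $R$. This
contradicts (b), and the proof is complete.

The last argument also shows that discreteness of the sizes is not essential for
suppressing the peaks. Consider a distribution of radii in $[0.1,1.1]$,
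continuous or not, that is weakly close to ours. It can be packed almost as
densely, by dilating the design slightly and putting the few unmatched spheres in
a separate phase. If it is close enough, its densest states have $B<\theta$ for
the spheres of radius above $0.9$.

Our result has definite limits. The size distribution is broad, with a
polydispersity of about $0.9$, and finely tuned. We draw no conclusion about the
Schulz distributions of Ref.~\cite{ckdks}. The solid is a glass in the sense that
it is rigid, nonperiodic and free of Bragg peaks, but it is not isotropic.
Locally it is a slightly strained crystal, and it keeps long-range
bond-orientational order. At finite pressure we show that the Bragg amplitudes
are small, not that they vanish, and we do not locate a transition. The constants
come in part from compactness, so we give no values for $\epsilon$, $\epsilon'$
or the pressure required. The proof relies on the computer-assisted theorem of
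Ref.~\cite{hales}, including its case of equality.

In summary, size dispersity alone can destroy the positional order of hard
spheres in three dimensions. For the mixture constructed here, the close-packed
equilibrium state has no Bragg peaks in any jammed species. It is stable against
every other structure, including the fractionated crystals that could not be
treated in density functional theory, and the equilibrium states lose their Bragg
amplitude as they approach it under compression.

\begin{thebibliography}{99}

\bibitem{pusey} P. N. Pusey and W. van Megen, Nature {\bf 320}, 340 (1986).

\bibitem{ckdks} P. Chaudhuri, S. Karmakar, C. Dasgupta, H. R. Krishnamurthy,
and A. K. Sood, Phys. Rev. Lett. {\bf 95}, 248301 (2005);
arXiv:cond-mat/0503685.

\bibitem{sollich} M. Fasolo and P. Sollich, Phys. Rev. Lett. {\bf 91}, 068301
(2003); P. Sollich and N. B. Wilding, {\it ibid.} {\bf 104}, 118302 (2010).

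\bibitem{complex} B. A. Lindquist, R. B. Jadrich, and T. M. Truskett,
J. Chem. Phys. {\bf 148}, 191101 (2018); P. K. Bommineni, N. R. Varela-Rosales,
M. Klement, and M. Engel, Phys. Rev. Lett. {\bf 122}, 128005 (2019).

\bibitem{meilof} L. Meilof, L. Filion, and F. Smallenburg, arXiv:2612.13236.

\bibitem{hopkins} A. B. Hopkins, F. H. Stillinger, and S. Torquato,
Phys. Rev. E {\bf 85}, 021130 (2012).

\bibitem{corwin} V. M. Bolton-Lum, R. C. Dennis, P. K. Morse, and E. I. Corwin,
arXiv:2404.07492.

\bibitem{fernique} T. Fernique, arXiv:2006.14232.

\bibitem{fhs} T. Fernique, A. Hashemi, and O. Sizova, arXiv:1810.02231.

\bibitem{radin} C. Radin, Rev. Math. Phys. {\bf 3}, 125 (1991); A. van Enter and
J. Mi\c{e}kisz, arXiv:2009.02586.

\bibitem{zhang} G. Zhang, F. H. Stillinger, and S. Torquato, arXiv:1709.07947.

\bibitem{mozes} S. Mozes, J. Analyse Math. {\bf 53}, 139 (1989), Theorem 4.5. We
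use the statement for square substitutions with unique derivation in M. Hochman
and T. Meyerovitch, arXiv:math/0703206, Theorem 5.1.

\bibitem{hales} T. C. Hales, Ann. Math. {\bf 162}, 1065 (2005). The maximum and
the case of equality are Theorems 1.6 and 1.7 of arXiv:math/9811078.

\bibitem{fh} S. P. Ferguson and T. C. Hales, arXiv:math/9811072, Sec.~3, in
particular Eqs.~(3.8)--(3.12) and the proof of Proposition 3.14.

\bibitem{para} R. Hosemann and S. N. Bagchi, {\it Direct Analysis of Diffraction
by Matter} (North-Holland, Amsterdam, 1962). For the effect of tile lengths on
substitution spectra, see A. Clark and L. Sadun, Ergodic Theory Dynam. Systems
{\bf 23}, 1043 (2003).

\bibitem{hoffman} A. J. Hoffman, J. Res. Natl. Bur. Stand. {\bf 49}, 263 (1952).

\bibitem{book} T. C. Hales, {\it Dense Sphere Packings} (Cambridge University
Press, Cambridge, 2012), Sec.~1.3.

\end{thebibliography}

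\end{document}
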